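\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
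\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}
\newcommand{\bY}{\mathbf Y}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{Closed Range for Holonomic Systems on Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a real reductive group $G$ and a finitely generated $\fg$-module $N$, we study the spaces $\Tor_i(\Sc(G),N)$, where $\Sc(G)$ is the Schwartz algebra. We prove that if $N$ is holonomic, with no assumption of regularity or equivariance, then these spaces are Hausdorff and are Casselman--Wallach representations of $G$. We deduce this from a general criterion: a morphism of smooth Fr\'echet representations of moderate growth has closed image once its algebraic cokernel has finite $K$-multiplicities and is killed by an ideal of finite codimension in the center of the enveloping algebra. We also prove a version of the theorem for spherical varieties.
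\end{abstract}

\tableofcontents

\section{Introduction}

Many representations of a real reductive group are constructed as homologies of complexes of invariant differential operators. The main analytic difficulty in such a construction is to show that the differentials have closed images. Without this, the homologies are not Hausdorff, and the theory of admissible representations does not apply to them.

For hyperfunction coefficients, this closed range problem was solved in wide generality in \cite{SW,Wong,KSd}. For Schwartz coefficients, which are the ones that occur in automorphic forms and in branching laws, it has been treated one family of complexes at a time.

In this paper, we solve the problem with Schwartz coefficients for all holonomic invariant systems on the group. Such a system may have irregular singularities, and it need not be attached to any subgroup, so there is no orbit filtration adapted to it. Instead, we show that closedness follows from two algebraic finiteness properties of the homology, and we verify these using $\cD$-modules.

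\subsection{Main Results}

Let $\bG$ be a connected reductive algebraic group over $\RR$, let $G$ be an open subgroup of $\bG(\RR)$, and let $K\subseteq G$ be a maximal compact subgroup. We write $G_\CC=\bG(\CC)$, and $\fg,\fk$ for the complexified Lie algebras. Let $\cU$ be the enveloping algebra of $\fg$ and let $\cZ$ be its center.

Let $\Sc(G)$ be the space of Schwartz densities on the Nash manifold $G$. The group acts on it by left translations, and $\cU$ acts on the right by convolution. The dual action on the space $\Sc'(G)$ of tempered generalized functions is by left invariant differential operators. For a finitely generated $\cU$-module $N$, we topologize $\Tor_i^\cU(\Sc(G),N)$ using a resolution of $N$ by free modules of finite rank. The topology does not depend on the resolution.

We say that a finitely generated $\cU$-module $N$ is \emph{holonomic} if it is killed by an ideal of finite codimension in $\cZ$, and its associated variety satisfies
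\[
\dim(\AV(N)\cap O)\le \tfrac12\dim O\quad\text{for every nilpotent orbit } O\subseteq\fg^*.
\]
This class contains the global sections of all holonomic twisted $\cD$-modules on the flag variety (Remark~\ref{rmk:examples}). Examples are the Harish-Chandra modules of any real form of $\fg$, the highest weight modules for any Borel subalgebra, and the Whittaker modules. Our main result is the following.

\begin{introthm}[Main Theorem]\label{thm:main}
Let $N$ be a holonomic $\fg$-module. For every $i$:
\begin{enumerate}
\item The space $\Tor_i^\cU(\Sc(G),N)$ is Hausdorff, and it is a Casselman--Wallach representation of $G$.
\item The space $\Ext^i_\cU(N,\Sc'(G))$ is its strong dual. In particular, it is the distribution globalization of a Harish-Chandra module.
\end{enumerate}
\end{introthm}

Hausdorffness can fail if either of the two conditions in the definition of holonomicity is dropped (Remark~\ref{rmk:sharp}). In terms of differential equations, the theorem shows that, up to translations, there are only finitely many global obstructions to tempered solvability.

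\begin{introcor}\label{cor:solv}
Let $P$ be a $b\times a$ matrix over $\cU$ such that $\cU^a/\cU^bP$ is holonomic. There are $K$-finite rows $\phi_1,\dots,\phi_r\in\Sc(G)^b$ with the following property. For $v\in\Sc'(G)^b$, the system $Pu=v$ has a solution $u\in\Sc'(G)^a$ if and only if
\begin{enumerate}
\item $Rv=0$ for every row $R\in\cU^b$ with $RP=0$, and
\item $\langle g\phi_j,v\rangle=0$ for all $g\in G$ and all $j$.
\end{enumerate}
\end{introcor}

The analytic content of Theorem~\ref{thm:main} lies in a criterion which makes no reference to differential operators. From now on, a \emph{representation} is a smooth Fr\'echet representation of moderate growth, and morphisms are continuous. For a $K$-type $\tau$, we denote by $e_\tau$ the projector onto the $\tau$-isotypic component.

\begin{introthm}\label{thm:criterion}
Let $d\colon V\to W$ be a morphism of representations of $G$, and assume that the algebraic quotient $W/dV$ is killed by an ideal of finite codimension in $\cZ$.
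\begin{enumerate}
\item If $d(e_\tau V)$ is closed for every $\tau$, then $dV$ is closed.
\item If $e_\tau W/d(e_\tau V)$ is finite dimensional for every $\tau$, then $dV$ is closed and $W/dV$ is a Casselman--Wallach representation.
\end{enumerate}
\end{introthm}

No finiteness is required of $V$ and $W$ themselves. This allows us to replace the group by other varieties. Let $\bY$ be a smooth quasi-projective $\bG$-variety over $\RR$, and let $Y\subseteq\bY(\RR)$ be a $G$-invariant open semi-algebraic subset. Algebraic differential operators on $\bY_\CC$ act on the right on the space $\Sc(Y)$ of Schwartz densities.

\begin{introthm}\label{thm:spherical}
Let $H$ be a connected complex reductive group acting on $\bY_\CC$ and commuting with $G_\CC$. Assume that a Borel subgroup of $G_\CC\times H$ has finitely many orbits on $\bY_\CC$. Then, for every ideal $I\subseteq\cZ$ of finite codimension and every holonomic $\fh$-module $N$, the spaces
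\[
\Tor_i^{\cZ\otimes \cU(\fh)}\bigl(\Sc(Y),\,(\cZ/I)\otimes N\bigr)
\]
are Hausdorff, and they are Casselman--Wallach representations of $G$.
\end{introthm}

We record two special cases in degree $0$.

\begin{introcor}\label{cor:closed}
Let $I\subseteq\cZ$ be an ideal of finite codimension. The following subspaces are closed, and the quotients by them are Casselman--Wallach representations.
\begin{enumerate}
\item The subspace $I\Sc(Y)\subseteq\Sc(Y)$, if $\bY_\CC$ is a spherical $G_\CC$-variety.
\item The subspace $\Sc(G)I+\sum_{\eta\in\fh}\Sc(G)(\eta-\psi(\eta))\subseteq\Sc(G)$, where $\fh$ is the Lie algebra of a spherical subgroup of $G_\CC$, not necessarily defined over $\RR$, and $\psi$ is any character of $\fh$.
\end{enumerate}
\end{introcor}

\subsection{Related Work}

Schmid and Wolf \cite{SW} proved closed range for the Cauchy--Riemann complexes with hyperfunction coefficients on the $G$-orbits in the flag variety. Wong \cite{Wong} treated Dolbeault complexes on open orbits in partial flag varieties, and Kashiwara and Schmid \cite{KSd} treated equivariant constructible sheaves and the systems defined by Harish-Chandra modules. These results produce maximal and minimal globalizations, and they do not control growth at infinity. For an irregular module even the underlying Harish-Chandra module is sensitive to growth, as one sees from the exponentially growing Whittaker functions. When $N$ is a Harish-Chandra module of $G$ itself, resolutions by sections of moderate growth were studied by Bunke and Olbrich \cite{BO}.

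On the Schwartz side, Hausdorffness is known for several specific complexes. These include the relative de Rham complex of a Nash submersion \cite{AC}, the twisted homology of the mirabolic nilradical \cite{AGS}, and the homological theta lifts \cite{GX}. Recently, Xiao and Yu \cite{XY} proved Casselman's comparison conjecture, and with it the Casselman--Wallach property for the homology of the nilradical of a real parabolic subgroup. Each of these proofs uses a filtration adapted to the complex at hand. We are not aware of an earlier general statement of the type of Theorem~\ref{thm:main} or Theorem~\ref{thm:criterion}.

Our notion of holonomicity is a numerical weakening of Losev's \cite{Lo}. The use of holonomic $\cD$-modules to bound multiplicities, and the dimension estimate in \S\ref{subsec:dim}, follow \cite{AGM,AG24}. We need finiteness in all degrees, and for this we rely on the finiteness of tempered solution complexes of holonomic $\cD$-modules \cite{Mo,DK,KS16}.

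Two parts of our argument adapt classical ideas to Schwartz coefficients. Changing a Borel subalgebra along a simple root is the method of intertwining functors and of change of polarization \cite{BB83,SW}. Localizing a topological representation on the flag variety and filtering by real orbits is the method of Hecht and Taylor \cite{HT}. From \cite{AC} we take the homotopy form of the Schwartz de Rham theorem, and the technique of proving closedness by removing one closed stratum at a time.

\subsection{Outline of the Proof}

\subsubsection{Borel Subalgebras}
We first show that $H^*(\fb,\Sc(G)\otimes\CC_\lambda)$ is a Casselman--Wallach representation for every Borel subalgebra $\fb\subseteq\fg$. If $\fb$ lies in a minimal real parabolic subalgebra, the complex reduces to principal series. Otherwise, we place $\fb$ on a projective line in the flag variety $X$, whose point at infinity lies in a smaller $G$-orbit. We then compute the Schwartz complex of the remaining affine line in two ways. The Poincar\'e lemma relates it to $\fb$, and the cokernel of $\bar\partial$ on $\Sc(\CC)$ relates it to the point at infinity. A stratification extends the result to all Nash families of Borel subalgebras.

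\subsubsection{The Criterion}
We apply this to the group $G\times G$ and the family $G\times X\to X\times X$. By the theorem of Beilinson and Bernstein, the top cohomology of the resulting complex is $\Sc(G)/I\Sc(G)$, for a maximal ideal $I\subseteq\cZ$. Hence this quotient is a Casselman--Wallach representation of $G\times G$. It follows that, modulo $I$, every Schwartz density is a convolution factoring through a fixed finite set of $K$-types. This is an exact identity, with no closure involved, so it can be applied to the possibly non-Hausdorff space $W/dV$. This gives Theorem~\ref{thm:criterion}.

\subsubsection{Finiteness}
The center $\cZ$ acts on $\Tor_i^\cU(\Sc(G),N)$ through $N$, so it remains to bound the $K$-multiplicities. These are computed by $\cD$-modules on $\bG$, which are holonomic by a dimension count over each nilpotent orbit.

\section{Casselman--Wallach Complexes}

This section collects the formal properties of complexes of representations that we need. Variants of them appear in \cite{HT,GX,XY}.

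The algebra $\Sc(G)$ acts on every representation $V$ through a continuous map $\Sc(G)\hot V\to V$. By the Dixmier--Malliavin theorem \cite{DM}, the vectors $\phi v$, for $\phi\in\Sc(G)$ and $v\in V$, span $V$. A representation is \emph{Casselman--Wallach} if its $K$-finite vectors form an admissible $(\fg,K)$-module of finite length. We use the Casselman--Wallach theorem in the following form: such a representation is spanned by the vectors $\phi v$ with $\phi\in\Sc(G)$ and $v$ a $K$-finite vector (\cite{Ca}, \cite[Chapter 11]{Wa}, \cite{BK}).

\begin{lem}\label{lem:closedimage}
A morphism from any representation to a Casselman--Wallach representation has closed image.
\end{lem}

\begin{proof}
The closure $W$ of the image is Casselman--Wallach. The image is dense in each of the finite dimensional spaces $e_\tau W$, so it contains all the $K$-finite vectors of $W$. Since it is stable under $\Sc(G)$, it equals $W$.
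\end{proof}

The cohomology of a complex of representations is always taken algebraically, and is endowed with the quotient topology.

\begin{defn}
A \emph{Casselman--Wallach complex} is a bounded complex of representations whose cohomologies are Hausdorff and are Casselman--Wallach representations.
\end{defn}

This class is closed under shifts and direct summands. By Lemma~\ref{lem:closedimage}, it contains the bounded complexes of Casselman--Wallach representations.

\begin{prop}\label{prop:twothree}
For bounded complexes of representations, the following hold.
\begin{enumerate}
\item If a morphism $C\to D$ induces a bijection $H^i(C)\to H^i(D)$, then this bijection is a homeomorphism.
\item If two terms of a short exact sequence are Casselman--Wallach complexes, then so is the third.
\end{enumerate}
\end{prop}

\begin{proof}
We write $Z^i$ and $B^i$ for cocycles and coboundaries. For (1), the map of Fr\'echet spaces $Z^i(C)\oplus D^{i-1}\to Z^i(D)$ is onto, and hence open.

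For (2), let $0\to C_1\to C_2\to C_3\to 0$ be exact. The complexes $C_3$, $C_1[1]$ and $C_2[1]$ are quasi-isomorphic to the cones of
\[
C_1\to C_2,\qquad C_2\to C_3,\qquad \Cone(C_1\to C_2)\to C_1[1],
\]
respectively. By (1), it therefore suffices to treat the cone $E$ of a morphism $\alpha\colon C\to D$ of Casselman--Wallach complexes. The kernel $Z'$ of $Z^i(E)\to H^{i+1}(C)$ is closed and contains $B^i(E)$. The map $Z^i(D)\oplus E^{i-1}\to Z'$ is onto, and hence open. The preimage of $B^i(E)$ under it consists of the pairs $(z,e)$ for which $[z]$ lies in the image of $H^i(\alpha)$, and this set is closed by Lemma~\ref{lem:closedimage}. Hence $B^i(E)$ is closed. By the long exact sequence, the $K$-finite vectors of the representation $H^i(E)$ form an admissible module of finite length.
\end{proof}

\section{Schwartz Complexes over the Flag Variety}\label{sec:flag}

In this section $G$ is connected. We attach a complex of representations to every Nash family of Borel subalgebras, and we prove that it is a Casselman--Wallach complex (Theorem~\ref{thm:free}).

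All our Nash manifolds are affine, and all open covers are finite and semi-algebraic. We refer to \cite{AG08,CS} for Schwartz sections and tempered functions, and we identify functions and densities on $G$ and on $\CC$ using Haar measures. For a Nash manifold $M$, let $\Omega_\Sc(M)$ be the de Rham complex of Schwartz forms. By \cite{AC}, which refines \cite{AG10}, there is a continuous homotopy equivalence
\begin{equation}\label{eq:derham}
\Omega_\Sc(M)\simeq H^*_c(M,\CC),
\end{equation}
where the right-hand side is finite dimensional and has zero differential.

\subsection{Twisted Manifolds}

Let $X$ be the flag variety of $\fg$, regarded as a Nash manifold, and let $\fb_x$ be the Borel subalgebra corresponding to $x\in X$. Let $Y$ be a Nash $G$-manifold and let $f\colon Y\to X$ be an equivariant Nash map. Since $\fg$ acts transitively on $X$, the map $T_\CC Y\to f^*T^{1,0}X$ is onto. We denote its kernel by $\cV_Y$. It consists of the complex tangent vectors that kill $\varphi\circ f$ for all local holomorphic functions $\varphi$, so it is an involutive Nash subbundle.

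\begin{defn}
A \emph{twist} on $(Y,f)$ is an equivariant complex Nash line bundle $\cL$ with an invariant connection $\nabla$ along $\cV_Y$, satisfying the following condition. On each member of some open cover, $\cL$ has a Nash trivialization in which the connection form is the restriction to $\cV_Y$ of a finite sum
\begin{equation}\label{eq:log}
\sum_j c_j\,\frac{du_j}{u_j},\qquad c_j\in\CC,\quad u_j\text{ a nowhere vanishing complex Nash function}.
\end{equation}
We refer to $Y$, together with $f$ and a twist, as a \emph{twisted $G$-manifold}.
\end{defn}

Such a connection is flat. We thus obtain a bounded complex of representations
\[
\cC(Y):=\bigl(\Sc(Y,\Lambda^\bullet\cV_Y^*\otimes\cL),\ d_\nabla\bigr).
\]
Twists pull back along equivariant Nash maps. In particular, they restrict to invariant Nash submanifolds.

\begin{example}\label{ex:gamma}
Let $x\in X$, let $\lambda$ be a character of $\fb_x$, and let $\gamma_0\colon T\to G_\CC$ be a Nash map. On $Y=G\times T$, set
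\[
\gamma(g,t)=g\gamma_0(t),\qquad f=\gamma\cdot x,\qquad \omega=\gamma^{-1}d\gamma\colon T_\CC Y\to\fg.
\]
Then $\cV_Y=\omega^{-1}(\fb_x)$, and the trivial bundle with the connection form $\lambda\circ\omega$ is a twist. Indeed, let $B_x\subseteq G_\CC$ be the stabilizer of $x$, and let $\varsigma$ be an algebraic local section of $G_\CC\to X=G_\CC/B_x$. Then $\gamma=(\varsigma\circ f)\,b$ for a Nash map $b$ into $B_x$, and $\omega=b^{-1}db$ on $\cV_Y$. Since $\lambda$ is a complex linear combination of differentials of algebraic characters of $B_x$, the form $\lambda\circ\omega$ is of the type \eqref{eq:log}.
\end{example}

When $T$ is a point and $\gamma_0=1$, we get the Chevalley--Eilenberg complex for the action by right translations,
\[
\cC(x,\lambda):=C^\bullet(\fb_x,\Sc(G)\otimes\CC_\lambda).
\]
We say that $x$ is \emph{good} if $\cC(x,\lambda)$ is a Casselman--Wallach complex for every $\lambda$.

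\subsection{Cells and Closed Strata}

We need two local computations. The first concerns a cell that is mapped into a single orbit. Unless stated otherwise, $G$ acts on a product $G\times T$ through the first factor.

\begin{prop}[Poincar\'e Lemma]\label{prop:poincare}
Let $Y=G\times\RR^n$ be a twisted $G$-manifold. Assume that $\cL$ is equivariantly trivial, with connection form $\theta$, and that $f(g,t)=g\,s(t)x$ for a Nash map $s\colon\RR^n\to G$. Then $\cC(Y)$ is equivariantly homotopy equivalent to $\cC(x,\lambda)[-n]$ for a character $\lambda$ of $\fb_x$. If $s(t_0)=1$, then $\lambda$ is the restriction of $\theta$ to $G\times\{t_0\}$.
\end{prop}

\begin{proof}
Using the equivariant Nash diffeomorphism $(g,t)\mapsto(gs(t),t)$, we may assume that $s=1$. Then $\cV_Y=\fb_x\oplus T_\CC\RR^n$, where $\fb_x$ stands for left invariant vector fields. By invariance, $\theta=\theta_1+\theta_2$ for a function $\theta_1\colon\RR^n\to\fb_x^*$ and a one-form $\theta_2$ on $\RR^n$. Flatness says that $\theta_1$ is a constant character $\lambda$ and that $\theta_2$ is closed. Write $\theta_2=du/u$ for a smooth nowhere vanishing function $u$.

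We claim that $u^{\pm1}$ are tempered. The form $\theta_2$ is the restriction of $\theta$ to $\{1\}\times\RR^n$, so it is of the type \eqref{eq:log} on the members of a finite cover. After a refinement, each member is connected and each $u_j$ maps it into an open half-plane bounded by a line through $0$. On such a member $u$ is a constant multiple of $\prod_ju_j^{c_j}$, where the arguments of the $u_j$ are bounded. So $u^{\pm1}$ are tempered on each member, and hence on $\RR^n$.

Multiplication by $u$ now identifies $\cC(Y)$ with $\cC(x,\lambda)\hot\Omega_\Sc(\RR^n)$, and we apply \eqref{eq:derham}.
\end{proof}

The second computation shows that normal derivatives along a closed stratum do not contribute to the cohomology.

\begin{prop}[Excision]\label{prop:excision}
Let $Y$ be a twisted $G$-manifold and let $Z\subseteq Y$ be a closed invariant Nash submanifold. Assume that $Z$ is the zero set of a Nash submersion $(t_1,\dots,t_c)$ defined on an open semi-algebraic neighborhood of $Z$. Then the restriction map
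\[
Q:=\cC(Y)/\cC(Y\setminus Z)\longrightarrow\cC(Z)
\]
is a quasi-isomorphism.
\end{prop}

\begin{proof}
The map is onto, so we have to show that its kernel $Q'$ is acyclic. For this we may forget the action of $G$. The complex $Q$ does not change when we replace $Y$ by an open semi-algebraic neighborhood of $Z$.

Since $Z$ is invariant, $T_\CC Z$ maps onto $f^*T^{1,0}X$. Hence $\cV_Y+T_\CC Z=T_\CC Y$ along $Z$. This means that the restrictions of the $dt_j$ to $\cV_Y$ are independent along $Z$. Their common kernel there is $\cV_Z$. After shrinking $Y$, we use a Nash Hermitian metric to choose Nash sections $v_j$ of $\cV_Y$ with $v_j(t_i)=\delta_{ij}$. Let $\iota_j$ be the contraction with $v_j$, and set $\iota=\sum_jt_j\iota_j$. Then
\[
L:=d_\nabla\iota+\iota d_\nabla=\nu+\sum_jt_j(d_\nabla\iota_j+\iota_jd_\nabla),\qquad \nu:=\sum_j dt_j\wedge\iota_j.
\]
The bundle endomorphism $\nu$ is diagonalizable with eigenvalues in $\{0,\dots,c\}$. Along $Z$, its image is the kernel of the restriction to $\Lambda^\bullet\cV_Z^*\otimes\cL$.

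Let $F^k\subseteq Q$ consist of the classes of the sections vanishing to order at least $k$ along $Z$. By Borel's lemma for Schwartz sections \cite[Propositions 8.2 and 8.3]{CS}, we have $Q=\varprojlim Q/F^k$, and
\[
F^k/F^{k+1}=\bigoplus_{|\beta|=k}t^\beta\,\Sc\bigl(Z,(\Lambda^\bullet\cV_Y^*\otimes\cL)|_Z\bigr).
\]
The commutator of $d_\nabla\iota_j+\iota_jd_\nabla$ with $t_i$ is $\delta_{ij}$. It follows that $L$ preserves $F^k$ and acts on $F^k/F^{k+1}$ as $k+\nu$. This operator is invertible for $k\ge1$. It is also invertible on $Q'/F^1$, which is the space of Schwartz sections of the image of $\nu$. By completeness, $L$ is bijective on $Q'$. On the other hand, $\iota(Q)\subseteq F^1\subseteq Q'$, so $L$ is null-homotopic on $Q'$. Hence $Q'$ is acyclic.
\end{proof}

\subsection{Borel Subalgebras}

We now show that all the points of $X$ are good. We start with the closed orbit.

\begin{prop}\label{prop:closedorbit}
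If $\fb_x$ is contained in the complexified Lie algebra of a minimal parabolic subgroup of $G$, then $x$ is good.
\end{prop}

\begin{proof}
Write the parabolic subgroup as $M_0A_0N_0$ with $M_0\subseteq K$. Then $\fb_x=\fb_\fm\oplus\fa\oplus\fn$, where $\fb_\fm$ is a Borel subalgebra of $\fm$. Let $n=\dim A_0N_0$. The Iwasawa decomposition and the multiplication by the tempered function $a^\lambda$ identify $C^\bullet(\fa\oplus\fn,\Sc(G)\otimes\CC_\lambda)$ with $C^\infty(K)\hot\Omega_\Sc(A_0N_0)$. By \eqref{eq:derham}, its cohomology is concentrated in degree $n$. Integration over $A_0N_0$ identifies it with $J\otimes\CC_\lambda$, where $J\simeq C^\infty(K)$ is smoothly induced from a character of $A_0N_0$, and $M_0$ acts on $J$ by right translations. By the Hochschild--Serre spectral sequence, this integration is a quasi-isomorphism
\[
\cC(x,\lambda)\to C^\bullet(\fb_\fm,J\otimes\CC_\lambda)[-n].
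\]

Let $\Delta$ be the Laplacian of a bi-invariant metric on $M_0$. For every $\fm$-module $E$ we have
\[
H^*(\fb_\fm,E\otimes\CC_\lambda)=\Ext^*_{\fm}\bigl(\cU(\fm)\otimes_{\cU(\fb_\fm)}\CC_{-\lambda},E\bigr),
\]
so $\Delta$ acts on this space by a scalar $c$ independent of $E$. Since $\Delta-c$ is elliptic on the compact group $M_0$, convolution with its Green's distribution gives a decomposition $J=J_0\oplus J_1$ of $G\times M_0$-representations, where $J_0$ is a finite sum of $M_0$-isotypic components and $\Delta-c$ is invertible on $J_1$. The complex of $J_1$ is therefore acyclic. The representation $J_0$ is a finite sum of principal series, so its complex consists of Casselman--Wallach representations.
\end{proof}

To move between orbits, let $\fp\subseteq\fg$ be a parabolic subalgebra of semisimple rank one, with radical $\fr$ and nilradical $\fu$. Let $(e_+,h,e_-)$ be an $\mathfrak{sl}_2$-triple in $\fp$, and define $x_0,x_\infty\in X$ by
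\[
\fb_{x_0}=\CC h+\CC e_-+\fr,\qquad \fb_{x_\infty}=\CC h+\CC e_++\fr .
\]
The Borel subalgebras contained in $\fp$ form a projective line, consisting of $x_\infty$ and the points $x_z=\exp(ze_+)x_0$ for $z\in\CC$. For a character $\lambda$ of $\fb_{x_0}$, Example~\ref{ex:gamma} with $\gamma_0(z)=\exp(ze_+)$ makes $G\times\CC$ a twisted $G$-manifold, which we denote by $Y_\lambda$. The restriction of its connection form to $G\times\{z\}$ is the character $\lambda\circ\Ad(\exp(-ze_+))$ of $\fb_{x_z}$. For fixed $z$, every character of $\fb_{x_z}$ arises in this way.

\begin{prop}\label{prop:line}
If $x_\infty$ is good, then $\cC(Y_\lambda)$ is a Casselman--Wallach complex for every $\lambda$.
\end{prop}

\begin{proof}
For $\xi\in\fg$, we have $\omega(\xi+a\partial_z+a'\partial_{\bar z})=\Ad(\exp(-ze_+))\xi+ae_+$. Hence $\cV_{Y_\lambda}$ is framed by $\partial_{\bar z}$ and by a copy of $\fp$, and
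\[
\cC(Y_\lambda)=C^\bullet\bigl(\fp\oplus\CC\partial_{\bar z},\ \Sc(G)\hot\Sc(\CC)\bigr).
\]
Here $\fp$ acts on $\Sc(G)$ by right translations, and on $\Sc(\CC)$ by
\[
e_+\mapsto-\partial_z,\qquad h\mapsto-2z\partial_z+\lambda(h),\qquad e_-\mapsto z^2\partial_z-\lambda(h)z,\qquad \eta\mapsto\lambda(\eta)\quad(\eta\in\fr).
\]

Integration against holomorphic polynomials gives a sequence
\begin{equation}\label{eq:dbar}
0\to\Sc(\CC)\xrightarrow{\ \partial_{\bar z}\ }\Sc(\CC)\to\CC[z]^*\to0,
\end{equation}
and we claim that it is exact. Up to constants, the Fourier transform turns $\partial_{\bar z}$ into multiplication by the complex coordinate $\zeta$, and it turns the moments into the derivatives $\partial_{\bar\zeta}^k$ at $0$. These derivatives can be prescribed arbitrarily by Borel's lemma. They all vanish exactly when the Taylor series is divisible by $\zeta$. In that case the function is divisible by $\zeta$, by Borel's lemma and the fact that functions flat at $0$ are divisible by $\zeta$. This proves the claim.

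We let $\fp$ act on $\CC[z]$ by the negatives of the transposed operators, so that \eqref{eq:dbar} is equivariant. For a $\fp$-module $E$ of countable dimension, set
\[
\Phi(E):=C^\bullet\bigl(\fp,\Hom_\CC(E,\Sc(G))\bigr).
\]
With the product topology, this is a complex of representations, and $\Phi$ is exact. Tensoring \eqref{eq:dbar} with the nuclear Fr\'echet space $\Sc(G)$, we obtain a quasi-isomorphism $\cC(Y_\lambda)\to\Phi(\CC[z])[-1]$.

For a Verma module $E=\cU(\fp)\otimes_{\cU(\fb_{x_\infty})}\CC_\mu$, the restriction $\Phi(E)\to\cC(x_\infty,-\mu)$ is a quasi-isomorphism by Shapiro's lemma. So $\Phi(E)$ is a Casselman--Wallach complex. Finally, $\fr$ acts on $\CC[z]$ by scalars, and as an $\mathfrak{sl}_2$-module $\CC[z]$ is a dual Verma module with highest weight vector $1$. It therefore has length at most two, and each of its simple constituents is a Verma module or the quotient of one Verma module by another. We conclude by Proposition~\ref{prop:twothree}.
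\end{proof}

\begin{prop}\label{prop:good}
Every point of $X$ is good.
\end{prop}

\begin{proof}
Let $\sigma$ be the conjugation of $\fg$ with respect to $G$. We argue by descending induction on $\delta(x):=\dim(\fb_x\cap\sigma\fb_x)$. Choose a $\sigma$-stable Cartan subalgebra $\mathfrak t\subseteq\fb_x$ (see \cite{Wolf}), and call the roots of $\fb_x$ positive. For a simple root $\alpha$, we apply the discussion above to $\fp=\fb_x+\fg_{-\alpha}$. There are three cases.

\emph{Case 1: there is a simple root $\alpha$ with $\sigma\alpha<0$ and $\sigma\alpha\ne-\alpha$.} Take $e_+\in\fg_{-\alpha}$ and $e_-\in\fg_\alpha$, so that $x_0=x$. The root $-\sigma\alpha$ is positive and different from $\alpha$, so $\sigma e_+\in\fu$. The algebra $\fb_x\cap\sigma\fb_x$ does not contain $\fg_\alpha$, so it lies in $\fb_{x_\infty}$, and hence in $\fb_{x_\infty}\cap\sigma\fb_{x_\infty}$. The latter also contains $e_+$. Thus $\delta(x_\infty)>\delta(x)$, and $\cC(Y_\lambda)$ is a Casselman--Wallach complex by Proposition~\ref{prop:line}.

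Set $s(z)=\exp(ze_++\bar z\,\sigma e_+)\in G$. The exponent lies in the nilradical of $\fb_{x_\infty}$, so $s$ is polynomial. Since $\fu$ acts trivially on the projective line, we have $s(z)x=x_z$. By Proposition~\ref{prop:poincare}, $\cC(Y_\lambda)\simeq\cC(x,\lambda)[-2]$, and so $x$ is good.

\emph{Case 2: there is a simple root $\alpha$ with $\sigma\alpha=-\alpha$ whose root $\mathfrak{sl}_2$ has the real form $\mathfrak{sl}_2(\RR)$.} Choose the triple in this real form. It integrates to a Nash homomorphism $SL_2(\RR)\to G$, which acts on the coordinate $z$ by M\"obius transformations. The Levi subalgebra $\fl=\mathfrak t+\fg_\alpha+\fg_{-\alpha}$ and the sum of the other root spaces are both $\sigma$-stable. Hence, for $z\in\CC\cup\{\infty\}$,
\[
\delta(x_z)=\dim(\fl\cap\fb_{x_z}\cap\sigma\fb_{x_z})+\dim(\fu\cap\sigma\fu).
\]
The first term is larger by one on $\RR\cup\{\infty\}$ than on its complement. The algebra $\fl\cap\fb_x$ is not $\sigma$-stable, so $x=x_w$ for a non-real $w$. By induction, $x_0$ and $x_\infty$ are good.

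Now $\cC(Y_\lambda)$ is a Casselman--Wallach complex by Proposition~\ref{prop:line}. So is $\cC(G\times\RR)$, by Proposition~\ref{prop:poincare} with $s(t)=\exp(te_+)$. By Propositions~\ref{prop:excision} and~\ref{prop:twothree}, the same holds for $\cC(G\times(\CC\setminus\RR))$. It therefore holds for its direct summand $\cC(G\times\mathbb H)$, where $\mathbb H$ is the half-plane containing $w$. The upper triangular matrices with positive diagonal act simply transitively on $\mathbb H$. This gives a Nash map $s\colon\mathbb H\to G$ with $s(z)x=x_z$ and $s(w)=1$. Applying Proposition~\ref{prop:poincare} and varying $\lambda$, we see that $x$ is good.

\emph{Case 3: every simple root either satisfies $\sigma\alpha>0$ or is compact imaginary.} Let $\Pi$ be the set of simple roots of the second kind, and let $\mathfrak q\supseteq\fb_x$ be the corresponding parabolic subalgebra. The span of $\Pi$ is $\sigma$-stable, so $\sigma$ takes every other simple root to a positive root outside this span. It follows that $\sigma$ preserves the set of positive roots outside the span, and hence $\sigma\mathfrak q=\mathfrak q$. The derived algebra of the Levi factor of $\mathfrak q$ has a compact real form, since all its simple roots are compact. So $\mathfrak q$ comes from a minimal parabolic subgroup, and Proposition~\ref{prop:closedorbit} applies.
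\end{proof}

\subsection{Families}

We can now pass from a single Borel subalgebra to an arbitrary Nash family.

\begin{thm}\label{thm:free}
Let $T$ be a Nash manifold. For every structure of a twisted $G$-manifold on $G\times T$, the complex $\cC(G\times T)$ is a Casselman--Wallach complex.
\end{thm}

\begin{proof}
The group $G$ has finitely many orbits on $X$ \cite{Wolf}. By semi-algebraic choice, we can write $f(1,t)=s(t)x(t)$ for semi-algebraic, possibly discontinuous, maps $s\colon T\to G$ and $x\colon T\to X$, where $x$ takes finitely many values. Call a Nash submanifold $Z\subseteq T$ a \emph{cell} if
\begin{itemize}
\item it is Nash diffeomorphic to some $\RR^n$,
\item it is the zero set of a Nash submersion defined on a neighborhood of it, and
\item on $Z$, the map $x$ is constant, the map $s$ is Nash, and $\cL|_{\{1\}\times Z}$ is trivial.
\end{itemize}
By generic smoothness and cell decomposition, every non-empty closed semi-algebraic set $R\subseteq T$ contains finitely many disjoint cells, open in $R$, whose complement in $R$ has smaller dimension. By induction on the dimension, there are open semi-algebraic sets $\varnothing=T_0\subseteq\dots\subseteq T_m=T$ such that each $Z_i=T_i\setminus T_{i-1}$ is a cell.

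By Proposition~\ref{prop:excision}, the quotient $\cC(G\times T_i)/\cC(G\times T_{i-1})$ is quasi-isomorphic to $\cC(G\times Z_i)$. This is a Casselman--Wallach complex by Propositions~\ref{prop:poincare} and~\ref{prop:good}. The result follows from Proposition~\ref{prop:twothree}.
\end{proof}

\section{The Criterion for Closed Image}

In this section we prove Theorem~\ref{thm:criterion}. Its hypotheses and conclusions do not change when $G$ is replaced by its identity component, so we keep assuming that $G$ is connected.

\subsection{The Schwartz Algebra Modulo the Center}

The first step is the case of the Schwartz algebra itself. Note that $I\Sc(G)=\Sc(G)I$ for every ideal $I\subseteq\cZ$.

\begin{thm}\label{thm:algebra}
For every maximal ideal $I\subseteq\cZ$, the subspace $I\Sc(G)$ is closed in $\Sc(G)$, and $\cA_I:=\Sc(G)/I\Sc(G)$ is a Casselman--Wallach representation of $G\times G$.
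\end{thm}

We shall realize $\cA_I$ in the complex of a twisted manifold for the group $\Gamma:=G\times G$, whose flag variety is $X\times X$. Let
\[
Y=G\times X,\qquad (a,b)\cdot(g,x)=(agb^{-1},bx),\qquad f(g,x)=(gx,x).
\]
The fiber of $\cV_Y$ at $(g,x)$ is $\fb_x\oplus T^{0,1}_xX$. Let $\cB$ be the holomorphic bundle on $X$ with fibers $\fb_x$, and let $m$ be its rank.

Fix a base point $o\in X$ and a character $\lambda$ of $\fb_o$, and let $\lambda_x$ be the conjugate character of $\fb_x$. Let $\cL$ be the pullback of $\Lambda^m\cB$ to $Y$. It has an invariant connection along $\cV_Y$ for which the pullbacks of holomorphic sections are flat, and we add to it the invariant form $(\xi,v)\mapsto\lambda_x(\xi)$. The result is a twist. Indeed, for algebraic local sections $\varsigma,\varsigma'$ of $G_\CC\to G_\CC/B_o$, this form is the restriction to $\cV_Y$ of $\lambda(b^{-1}db)$, where $b(g,x)=\varsigma'(gx)^{-1}g\,\varsigma(x)\in B_o$.

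\begin{prop}\label{prop:localization}
For every maximal ideal $I\subseteq\cZ$ we can choose $\lambda$ such that $H^i(\cC(Y))=0$ for $i>m$, and such that there is a continuous $\Gamma$-equivariant bijection $\cA_I\to H^m(\cC(Y))$.
\end{prop}

\begin{proof}
The complex $\cC(Y)$ is the total complex of
\[
\Sc(G)\hot\Omega^{0,q}(X,\Lambda^{p}\cB^*\otimes\Lambda^m\cB)=\Sc(G)\hot\Omega^{0,q}(X,\Lambda^{m-p}\cB),
\]
whose differentials are $\bar\partial$ and the fiberwise Chevalley--Eilenberg differential. By Poincar\'e duality for $\fb_x$, the latter is the differential that computes the homology of $\fb_x$ with coefficients in $\Sc(G)\otimes\CC_{\lambda'_x}$, where $\lambda'$ differs from $\lambda$ by a fixed character. Consider the corresponding algebraic tensor product
\[
P:=\cU\otimes\Omega^{0,\bullet}(X,\Lambda^\bullet\cB),
\]
with $\Omega^{0,q}(X,\Lambda^k\cB)$ placed in degree $q-k$. It is a bounded complex of free left $\cU$-modules, and we have a natural map
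\begin{equation}\label{eq:completion}
\Sc(G)\otimes_\cU P\to\cC(Y)[m].
\end{equation}
By Hodge theory, the Dolbeault complex of each $\Lambda^k\cB$ is continuously homotopy equivalent to its finite dimensional cohomology. So \eqref{eq:completion} is an isomorphism on $\bar\partial$-cohomology, and hence a quasi-isomorphism.

By the Dolbeault theorem and GAGA, applied to each $\Lambda^k\cB$, the complex $P$ computes the hypercohomology of the complex of algebraic sheaves $\cU\otimes\Lambda^\bullet\cB$. This complex is homogeneous, and its fiber at $x$ is the standard resolution of the Verma module $\cU\otimes_{\cU(\fb_x)}\CC_{\lambda'_x}$. It therefore resolves the homogeneous sheaf with these fibers. The antipode of $\cU$ identifies this sheaf with a sheaf $\cD_\mu$ of twisted differential operators on $X$.

We now use the theorem of Beilinson and Bernstein \cite{BB81}: for every $\mu$, the sheaf $\cD_\mu$ has no higher cohomology, its global sections are the quotient of $\cU$ by the ideal generated by a maximal ideal of $\cZ$, and all maximal ideals occur. Hence, for a suitable $\lambda$, the cohomology of $P$ is $\cU/\cU I$ in degree $0$, generated by the class of $1\otimes1$. We get
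\[
H^{m-j}(\cC(Y))\simeq\Tor^\cU_j(\Sc(G),\cU/\cU I),
\]
which vanishes for $j<0$. For $j=0$, the identification with $\cA_I$ is induced by the map $\phi\mapsto\phi\otimes1$, which is continuous and $\Gamma$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Let $\Gamma$ act diagonally on $\Gamma\times Y$, and pull back the twisted structure from $Y$. Then
\[
\cC(\Gamma\times Y)=\Omega_\Sc(\Gamma)\hot\cC(Y).
\]
The map $(\gamma,y)\mapsto(\gamma,\gamma^{-1}y)$ turns the diagonal action into the action on the first factor. So this is a Casselman--Wallach complex, by Theorem~\ref{thm:free} for the group $\Gamma$.

By \eqref{eq:derham}, its cohomology is $H_c^*(\Gamma,\CC)\otimes H^*(\cC(Y))$. Since $\Gamma$ is connected and $H^i(\cC(Y))=0$ for $i>m$, integration over $\Gamma$ induces a bijection
\[
H^{m+\dim\Gamma}(\cC(\Gamma\times Y))\to H^m(\cC(Y)).
\]
By Proposition~\ref{prop:twothree}(1), $H^m(\cC(Y))$ is a Casselman--Wallach representation of $\Gamma$. By Proposition~\ref{prop:localization}, $I\Sc(G)$ is the kernel of a continuous equivariant surjection from $\Sc(G)$ onto it. The theorem follows from the open mapping theorem.
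\end{proof}

\subsection{Reduction to Finitely Many \texorpdfstring{$K$}{K}-Types}

For a finite set $F$ of $K$-types, let $e_F=\sum_{\tau\in F}e_\tau$. Theorem~\ref{thm:algebra} has the following consequence for arbitrary representations.

\begin{prop}\label{prop:nakayama}
For every maximal ideal $I\subseteq\cZ$ there is a finite set $F$ of $K$-types with the following property. If $d\colon V\to W$ is a morphism of representations with $d(e_FV)=e_FW$, then
\[
W=dV+IW.
\]
\end{prop}

\begin{proof}
The Harish-Chandra module of $\cA_I$ is finitely generated. Choose $F$ such that $e_F\cA_I$ contains a set of generators, where $e_F$ acts on the left. Convolution is a morphism of $G\times G$-representations
\[
c\colon\Sc(G)\hot e_F\Sc(G)\to\Sc(G),
\]
where the first copy of $G$ acts on the first factor from the left, and the second acts on the second factor from the right. Using an approximate identity, we see that the closure of the image of $c$ in $\cA_I$ contains $e_F\cA_I$. So this image is dense, and by Lemma~\ref{lem:closedimage} it is all of $\cA_I$. In other words,
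\[
\Sc(G)=\operatorname{Im}(c)+I\Sc(G).
\]

The vectors $\phi w$ span $W$, and they lie in $IW$ when $\phi\in I\Sc(G)$. It remains to show that $c(\Psi)w\in dV$ for all $w\in W$ and $\Psi\in\Sc(G)\hot e_F\Sc(G)$. Letting the second factor of $\Psi$ act on $w$, we obtain an element of $\Sc(G)\hot e_FW$, which the action map takes to $c(\Psi)w$. The map of Fr\'echet spaces $e_FV\to e_FW$ is onto, so this element lifts to $\Sc(G)\hot e_FV$. The action map takes the lift to a vector $v\in V$ with $dv=c(\Psi)w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For (1), let $W'$ be the closure of $dV$. The space $d(e_\tau V)$ is closed and dense in $e_\tau W'$, so the two are equal for every $\tau$. By Proposition~\ref{prop:nakayama}, the $\cZ$-module $Q=W'/dV$ satisfies $Q=IQ$ for every maximal ideal $I$. An ideal of finite codimension in $\cZ$ contains a product $I_1\cdots I_k$ of maximal ideals, so some such product kills $Q$. Hence $Q=I_1\cdots I_kQ=0$.

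For (2), a continuous map of Fr\'echet spaces with finite dimensional cokernel has closed image, so (1) applies. Thus $W/dV$ is an admissible representation, killed by an ideal of finite codimension in $\cZ$. By a theorem of Harish-Chandra, its module of $K$-finite vectors has finite length.
\end{proof}

\section{Holonomic Systems}

To apply Theorem~\ref{thm:criterion}, we have to bound the $K$-multiplicities of a homology space before we know that it is Hausdorff. In this section we do so using $\cD$-modules, and we prove the remaining results of the introduction. The group $G$ is no longer assumed to be connected.

\subsection{Finite Multiplicities}

We use the following theorem, in which $T\mathcal{H}om$ is Kashiwara's functor of tempered cohomology (see \cite{KS96}).

\begin{thm}[{\cite{Mo}; see also \cite{DK,KS16}}]\label{thm:tempered}
Let $\mathcal M$ be a holonomic $\cD$-module on a compact complex manifold, and let $\mathcal F$ be an $\RR$-constructible sheaf on it. Then $R\Hom_\cD(\mathcal M,T\mathcal{H}om(\mathcal F,\cO))$ has finite dimensional cohomology.
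\end{thm}

In the language of Schwartz spaces, it takes the following form.

\begin{corl}\label{cor:finite}
Let $\bY$ be a smooth affine variety over $\RR$, let $D$ be the ring of algebraic differential operators on $\bY_\CC$, and let $Y\subseteq\bY(\RR)$ be open and semi-algebraic. For every holonomic $D$-module $M$, the spaces $\Tor_i^D(\Sc(Y),M)$ are finite dimensional.
\end{corl}

\begin{proof}
Choose a smooth projective compactification $j\colon\bY\to\overline\bY$ over $\RR$, and let $E$ be the boundary divisor. The module $\mathcal M=(j_*M)^{\mathrm{an}}$ is holonomic. Let $\mathcal F$ be the extension by zero of the orientation sheaf of $Y$. By \cite[\S5]{KS96}, the complex $T\mathcal{H}om(\mathcal F,\cO)$ is a shift of the sheaf $\mathcal T$ on $\overline\bY(\RR)$ of generalized functions on $Y$ that extend across the boundary of $Y$. This is a soft sheaf of $\cD(*E)$-modules, and its space of global sections is $\Sc'(Y)$.

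A resolution $P_\bullet$ of $M$ by free $D$-modules of finite rank gives a resolution of $\mathcal M$ by free $\cD(*E)$-modules. Since $\cD(*E)$ is a flat localization of $\cD$, we get
\[
R\Hom_\cD(\mathcal M,\mathcal T)\simeq\Hom_D(P_\bullet,\Sc'(Y)).
\]
By Theorem~\ref{thm:tempered}, this complex has finite dimensional cohomology. Its terms are duals of nuclear Fr\'echet spaces, so its differentials have closed images by the open mapping theorem. By the closed range theorem, the same holds for its predual $\Sc(Y)\otimes_DP_\bullet$, and the homologies of the two complexes are dual.
\end{proof}

Now let $\bY$ be a smooth quasi-projective $\bG$-variety of pure dimension, and let $Y\subseteq\bY(\RR)$ be invariant, open and semi-algebraic. Let $A$ be a non-negatively filtered algebra such that $\gr A$ is commutative and finitely generated. Suppose that we are given a filtered homomorphism from $A$ to the $G$-invariant differential operators on $\bY_\CC$. Taking symbols, we get a map $\mu_A\colon T^*\bY_\CC\to\operatorname{Spec}(\gr A)$. Let $\mu_\fg\colon T^*\bY_\CC\to\fg^*$ be the moment map. For a finitely generated $A$-module $M$ with a good filtration, set
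\[
\Lambda(M):=\mu_A^{-1}(\operatorname{supp}\gr M)\cap\mu_\fg^{-1}(\fk^\perp).
\]

\begin{prop}\label{prop:general}
Assume that $\dim\Lambda(M)\le\dim\bY$, and that $\Tor_i^A(\Sc(Y),M)$ is killed by an ideal of finite codimension in $\cZ$. Then $\Tor_i^A(\Sc(Y),M)$ is Hausdorff and is a Casselman--Wallach representation.
\end{prop}

\begin{proof}
We may assume that $G$, and hence $K$, is connected. Let $P_\bullet$ be a resolution of $M$ by free modules of finite rank, and let $C=\Sc(Y)\otimes_AP_\bullet$. We apply Theorem~\ref{thm:criterion}(2) to the differential from $C_{i+1}$ to the cycles in $C_i$. So it suffices to show that the complex $(C\otimes\tau)^K$ has finite dimensional homology for every $K$-type $\tau$.

Set $A'=\cU(\fk)\otimes A$ and $M'=\tau\otimes M$. The total Chevalley--Eilenberg complex $C_\bullet(\fk,C\otimes\tau)$ computes $\Tor^{A'}_*(\Sc(Y),M')$. Averaging over $K$ shows that $(C\otimes\tau)^K$ is a direct summand of the complex of $\fk$-modules $C\otimes\tau$. Hence $H_*(\fk,\CC)\otimes H_*((C\otimes\tau)^K)$ is a direct summand of $\Tor^{A'}_*(\Sc(Y),M')$, and it is enough to show that the latter is finite dimensional in each degree.

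The real points of $\bY$ lie in one affine open subvariety. Indeed, cut out the boundary of a projective closure by real forms of equal degree, and remove the zeros of the sum of their squares. Let $D$ be the ring of differential operators on this subvariety. Using a filtered free resolution of $M'$, we see that $\Tor^{A'}_q(D,M')$ has a good filtration whose associated graded module is a subquotient of $\Tor_q^{\gr A'}(\gr D,\gr M')$. Its characteristic variety therefore lies in $\Lambda(M)$, and so it is holonomic. We conclude by Corollary~\ref{cor:finite} and the spectral sequence
\[
\Tor^D_p\bigl(\Sc(Y),\Tor_q^{A'}(D,M')\bigr)\Longrightarrow\Tor^{A'}_{p+q}(\Sc(Y),M').\qedhere
\]
\end{proof}

\subsection{The Dimension Estimate}\label{subsec:dim}

It remains to bound the dimension of $\Lambda(M)$. The following argument is standard; compare \cite{AGM,AG24}.

\begin{lem}\label{lem:fibers}
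Let a connected complex reductive group $L$ act on a smooth variety $S$, with finitely many orbits of a Borel subgroup. Then the fiber of the moment map $\mu\colon T^*S\to\fl^*$ over a point of a nilpotent orbit $O$ has dimension at most $\dim S-\frac12\dim O$.
\end{lem}

\begin{proof}
Let $\fb\subseteq\fl$ be a Borel subalgebra. The set $\mu^{-1}(\fb^\perp)$ is the union of the conormal bundles to finitely many orbits, so its dimension is $\dim S$. We have $\dim(O\cap\fb^\perp)=\frac12\dim O$ by \cite[\S3.3]{CG}, and all the fibers of $\mu$ over $O$ are isomorphic.
\end{proof}

\begin{corl}\label{cor:dim}
In the setting of Theorem~\ref{thm:spherical}, let $\mathcal N\subseteq\fg^*$ be the nilpotent cone. Then
\[
\dim\bigl(\mu_\fg^{-1}(\mathcal N\cap\fk^\perp)\cap\mu_\fh^{-1}(\AV(N))\bigr)\le\dim\bY .
\]
\end{corl}

\begin{proof}
The variety $\AV(N)$ consists of nilpotent elements, and there are finitely many nilpotent orbits. So we may work over one product $O_1\times O_2\subseteq\fg^*\times\fh^*$ of nilpotent orbits. We have $\dim(O_1\cap\fk^\perp)\le\frac12\dim O_1$ by Kostant and Rallis \cite{KR}, and $\dim(O_2\cap\AV(N))\le\frac12\dim O_2$ by assumption. Now apply Lemma~\ref{lem:fibers} to $L=G_\CC\times H$.
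\end{proof}

\begin{rmk}\label{rmk:examples}
Let $\mathcal M$ be a holonomic twisted $\cD$-module on the flag variety $X$. The associated variety of $\Gamma(X,\mathcal M)$ lies in the image of the characteristic variety of $\mathcal M$ under the Springer map. On the preimage of a nilpotent orbit $O$, the symplectic form of $T^*X$ is pulled back from $O$. So this image meets $O$ in an isotropic subvariety, and $\Gamma(X,\mathcal M)$ is holonomic in our sense; see also \cite{Lo}.
\end{rmk}

\subsection{Proofs of the Main Results}

We now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\bY=\bG$ and $Y=G$, with $G$ acting by left translations and $H=G_\CC$ acting by right translations. By the Bruhat decomposition, a Borel subgroup of $G_\CC\times H$ has finitely many orbits. Let $A=\cU$ and $M=N$. The two moment maps are conjugate up to sign at every point of $T^*G_\CC$, so $\mu_\fg$ takes nilpotent values on $\Lambda(N)$. By Corollary~\ref{cor:dim}, $\dim\Lambda(N)\le\dim\bG$.

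The left and right actions of $\cZ$ on $\Sc(G)$ coincide. Hence the annihilator of $N$ in $\cZ$ kills $\Tor_i^\cU(\Sc(G),N)$, and (1) follows from Proposition~\ref{prop:general}.

For (2), let $P_\bullet$ be a resolution of $N$ by free modules of finite rank. The complex $\Hom_\cU(P_\bullet,\Sc'(G))$ is the strong dual of $\Sc(G)\otimes_\cU P_\bullet$. By (1), the latter is a complex of nuclear Fr\'echet spaces whose differentials have closed images. For such complexes, homology commutes with strong duality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solv}]
Extend $P$ to a free resolution of $N=\cU^a/\cU^bP$. The $1$-cycles are the rows $\phi\in\Sc(G)^b$ with $\phi P=0$. The $1$-boundaries are spanned by the rows $\psi R$ with $\psi\in\Sc(G)$ and $RP=0$. Choose $K$-finite cycles $\phi_1,\dots,\phi_r$ whose classes generate the Harish-Chandra module of $\Tor_1^\cU(\Sc(G),N)$. Their translates, together with the boundaries, span a dense subspace of the cycles. So the two conditions say exactly that $v$ vanishes on the kernel of $P\colon\Sc(G)^b\to\Sc(G)^a$. This map has closed image, since $\Tor_0^\cU(\Sc(G),N)$ is Hausdorff. By the Hahn--Banach theorem, $v$ vanishes on its kernel if and only if $v=Pu$ for some $u\in\Sc'(G)^a$.
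\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spherical}]
Take $A=\cZ\otimes\cU(\fh)$ and $M=(\cZ/I)\otimes N$. Since $\cZ/I$ is finite dimensional, the invariant polynomials on $\fg^*$ without constant term vanish on $\mu_\fg(\Lambda(M))$. So Corollary~\ref{cor:dim} gives $\dim\Lambda(M)\le\dim\bY$. The ideal $I$ is central in $A$ and kills $M$, so it kills all the Tor spaces. We conclude by Proposition~\ref{prop:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Part (1) is Theorem~\ref{thm:spherical} with $H$ trivial and $i=0$. In part (2), the quotient is $\Tor_0^\cU(\Sc(G),N)$ for
\[
N=\cU\Big/\Bigl(\cU I+\sum_{\eta\in\fh}\cU(\eta-\psi(\eta))\Bigr),
\]
and $\AV(N)\subseteq\fh^\perp$. Let $S$ be the spherical homogeneous space corresponding to $\fh$. The preimage of a nilpotent orbit $O$ in $T^*S$ has dimension $\dim S+\dim(O\cap\fh^\perp)$. By Lemma~\ref{lem:fibers}, this is at most $\dim S+\frac12\dim O$. Hence $N$ is holonomic, and Theorem~\ref{thm:main} applies.
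\end{proof}

Finally, we explain why both conditions in the definition of holonomicity are needed.

\begin{rmk}\label{rmk:sharp}
Let $\xi$ be an invariant vector field with Liouville slope on the two-dimensional torus. Its eigenvalues on the characters $n\ne0$ are non-zero, and along some sequence they decay faster than any power of $|n|$. If $G$ is this torus, then $N=\cU/\cU\xi$ satisfies the dimension condition, but $\Tor_0^\cU(\Sc(G),N)$ is not Hausdorff. This also shows that the assumption on $\cZ$ in Theorem~\ref{thm:criterion} cannot be omitted.

Now let $G=SL_2(\RR)\times SL_2(\RR)$, and regard $\xi$ as an element of $\fk$. Let $I$ be the kernel of the infinitesimal character of an irreducible spherical principal series, and let $N=\cU/(\cU I+\cU\xi)$. Then $\Tor_0^\cU(\Sc(G),N)=\cA_I/\cA_I\xi$. The matrix coefficients of the principal series show that $\cA_I$ contains the $K\times K$-type $(0,2n)$ for every $n\in\mathbb Z^2$. By Theorem~\ref{thm:algebra} and \cite{BK}, the topology of $\cA_I$ is defined by the $K\times K$-Sobolev norms of a single norm. So $\xi$ has no continuous inverse on the closed span of the non-trivial right $K$-types, and $\cA_I\xi$ is not closed.
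\end{rmk}

\end{document}
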